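# Approximating equivalences of homology manifolds by homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sufficiently fine homotopy equivalence between closed generalized $n$-manifolds with the disjoint disks property, $n\ge 11$, is close to a homeomorphism. The spaces need not be resolvable. In particular, cell-like maps between them are uniform limits of homeomorphisms, as the revised resolution conjecture predicts.

A *generalized $n$-manifold* is a finite-dimensional absolute neighborhood retract with the local homology of $\mathbb R^n$. We call it *closed* if it is compact and connected. It has the *disjoint disks property* (DDP) if any two maps of a 2-disk into it can be approximated by maps with disjoint images.

For $n\ge5$, Edwards [E] proved that a cell-like map from a manifold onto such a space with DDP is a limit of homeomorphisms. Quinn [Q2] found an integer $I(X)$ that decides whether such a map exists. Bryant, Ferry, Mio, and Weinberger [BFMW1, BFMW2] showed that this obstruction can be nontrivial. They proposed that generalized manifolds with DDP nevertheless behave like manifolds with new local models. One of their main conjectures extends Edwards' theorem to these spaces.

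**Revised resolution conjecture** (see [BFMW1]). Each generalized manifold $X$ is a cell-like image of one with DDP. When $X$ itself has DDP, every such map can be approximated by homeomorphisms.

The first half is the theorem of [BFMW3], for $n\ge6$. The difficulty in the second half is that a nonresolvable space has no charts from which to build isotopies.

There is a stronger question. Given a map $q$ from $Z$ to a metric space $B$, call $g:Y\to Z$ a *$\delta$-equivalence over $B$* if it has a homotopy inverse for which the tracks of both homotopies, mapped to $B$ by $q$ and $qg$, have diameter less than $\delta$. We omit $B$ when $q$ is the identity.

**Question 1** (Quinn [Q3, Problem 9.1]). Does the Chapman–Ferry approximation theorem [CF] hold for generalized manifolds with DDP?

Bryant and Ferry announced a result of this kind for specially constructed examples in 2018; we know of no published proof. We answer the question for all closed examples of high dimension.

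**Theorem 1.** *Let $X$ be a closed generalized $n$-manifold with DDP, $n\ge11$. For every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-equivalence to $X$ from a closed generalized $n$-manifold with DDP is within $\varepsilon$ of a homeomorphism.*

A cell-like map between compact Euclidean neighborhood retracts (ENRs) is a $\delta$-equivalence for every $\delta$ [L]. This gives the second half of the conjecture.

**Corollary 1.** *A cell-like map between closed generalized $n$-manifolds with DDP, $n\ge 11$, is a uniform limit of homeomorphisms.*

The space in which distances are measured need not have DDP.

**Theorem 2.** *Let $X$ be a compact connected ENR, $n\ge11$, and $\varepsilon>0$. There is $\delta>0$ with the following property. If $Y$ and $Z$ are closed generalized $n$-manifolds with DDP and $f':Y\to X$, $f:Z\to X$ are $\delta$-equivalences, then there is a homeomorphism $h:Y\to Z$ with $d(fh,f')<\varepsilon$.*

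**Corollary 2.** *For $n\ge 11$, any two DDP resolutions of a closed generalized $n$-manifold are homeomorphic.*

Generalized manifolds also occur as limits. If spaces of bounded dimension with a common local contractibility function have a finite-dimensional Gromov–Hausdorff limit, then the limit is an ENR, and they map to it by increasingly fine equivalences [P].

**Corollary 3.** *In such a sequence of closed generalized $n$-manifolds with DDP, $n\ge11$, all but finitely many terms are homeomorphic.*

We do not treat noncompact spaces or dimensions $5\le n\le10$.

***Remarks on the proof.*** We construct no isotopies. Instead we show that a fine equivalence can be made arbitrarily fine by a small homotopy. Doing this alternately in the two directions produces a homeomorphism in the limit, as in the theory of Menger manifolds [Be].

Below the middle dimension the improvement is the Bestvina–Walsh theorem, in the form proved by Bryant, Ferry, and Mio [BFM]. In the middle dimension we improve one control coordinate at a time, regarded as a height. We carry the homology kernel on a compact set and change the map near that set, so that all of it goes to height zero. Every part moves in the same direction, so no intersection numbers have to vanish.

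This is a form of Browder's handle exchange [Bro], and improving control one coordinate at a time is familiar from Chapman's work [C2]. The compact set is obtained by Stallings' method of embedding up to homotopy [S]. No surgery classification of generalized manifolds is used.

***Results that we use.*** Put
$$k=\lfloor (n-3)/2\rfloor,\qquad p=n-k-1.$$
Then $k\ge4$ and $p\le k+3$.

A map $Y\to Z$ is *$(\delta,j)$-connected over $B$* if every map of a polyhedron of dimension at most $j$ into $Z$, with a lift to $Y$ given on a subpolyhedron, is $\delta$-homotopic over $B$, relative to the subpolyhedron, to a map with a lift extending the given one. For ENRs the same property follows for compact metric pairs of dimension at most $j$, with a slightly larger $\delta$. A $UV^j$ map is one that is $(\delta,j+1)$-connected for every $\delta$.

**(A) General position** [Br, W]. In a generalized $n$-manifold with DDP, maps of polyhedra of dimensions $i,j\le n-3$ with $i+j<n$ can be approximated by maps with disjoint images.

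A closed set is a *$Z_j$-set* if maps of $j$-dimensional polyhedra can be approximated by maps missing it. By Alexander duality and the Hurewicz theorem, a $Z_j$-set has dimension at most $n-j-1$, and a $Z_2$-set of dimension at most $n-j-1$ is a $Z_j$-set.

**(B) Highly connected maps** [BFM]. Let $Y$ be a closed generalized $n$-manifold with DDP, let $j\le k$, and let $M$ be a finite connected polyhedron mapped to a metric space $B$. A map $Y\to M$ that is $(\delta,j+1)$-connected over $B$ is $C\delta$-homotopic over $B$ to a $UV^j$ map, where $C$ depends only on $j$. The same holds for compact connected ENR targets, since these are cell-like images of finite polyhedra [M].

**(C) Controlled algebra** [Q1]. A *geometric complex* is a finite based free chain complex over $\mathbb Z$ whose basis elements have locations in the control space. With arbitrarily fine control, the chains of a compact ENR are equivalent to a geometric complex of bounded dimension. The Hurewicz and Whitehead theorems hold in the controlled, or eventual, form of [Q1, §5].

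A homotopy equivalence $g:Y\to Z$ of closed generalized $n$-manifolds is onto on homology over each open subset of $Z$. By Poincaré duality, its kernel complex $K_*=C_{*+1}(Z,Y)$ is equivalent to its $n$-dual with arbitrarily fine control.

**(D) Projective modules.** For each $N$ there is a constant $C$ with the following property. If $e$ is an idempotent of radius at most $r$ on a geometric module located in a finite set $S\subset\mathbb R^N$, then there are geometric modules $F,F'$ located within $r$ of $S$ and an isomorphism
$$\operatorname{im}e\oplus F\cong F'$$
of radius at most $Cr$ in both directions.

Here is the deduction from the literature. Rescale so that $r=1$, and round locations to $\mathbb Z^N$. For any subset of $\mathbb Z^N$, the coarse assembly map in bounded $K$-theory is an isomorphism [RTY]. Since $K_i(\mathbb Z)=0$ for $i<0$, every bounded idempotent over such a subset is stably free. If no uniform $C$ existed, a sequence of counterexamples placed increasingly far apart would contradict this.

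**(E) Cell-like maps** [A, L]. Let $\pi:T\to J$ be a cell-like map of finite-dimensional compacta, with $T\subset\mathbb R^M$. Given a neighborhood $O$ of $\{(\pi(a),a):a\in T\}$ in $J\times\mathbb R^M$, there are a map $s:J\to\mathbb R^M$ with graph in $O$ and a homotopy $h_t$ from the inclusion of $T$ to $s\pi$ with $(\pi(a),h_t(a))\in O$.

**(F) Hilbert cube manifolds** [C1, F]. Let $Q$ be the Hilbert cube and $X$ a compact ANR. Then $X\times Q$ is homeomorphic to $B\times Q$ for a finite polyhedron $B$. If $Z$ is a compact ANR and $f:Z\to X$ is a sufficiently fine equivalence, then $f\times1_Q$ is close to a homeomorphism. The fineness required depends only on $X$ and the desired closeness.

***Improving one coordinate.*** Let $B\subset\mathbb R^N\times[0,\Lambda]$ be compact, with the maximum metric. Call the last coordinate *height*, and let $B'$ be the projection of $B$ to $\mathbb R^N$. Suppose that $B$ contains a compact set
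$$A=H\times[0,\Lambda]$$
and that all its other points have height $0$ or $\Lambda$. Let $\kappa(r)\to0$ as $r\to0$, and assume the following for $r$ in the domain of $\kappa$.

1. Each $r$-ball in $B$ or $H$ contracts in the concentric $\kappa(r)$-ball.
2. If two points of $B$ of heights $0$ and $\Lambda$ have projections within $r$ of each other, both lie within $\kappa(r)$ of $A$.

**Lemma 1.** *Given $n\ge11$, $N$, $\kappa$, and $\varepsilon$, there is $\delta>0$, independent of $\Lambda$, with the following property. Let $Y,Z$ be closed generalized $n$-manifolds with DDP. Suppose that $q:Z\to B$ is $(\delta,4)$-connected, and that $g:Y\to Z$ is a $\delta$-equivalence over $B'$ and is $(\delta,k+1)$-connected over $B$. Then $g$ is homotopic to an $\varepsilon$-equivalence over $B$. The tracks of the homotopy have diameter less than $\varepsilon$ in $B'$, and along them the height never rises by more than $\varepsilon$.*

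*Proof.* Sizes are measured in $B$. A quantity is *small* if it is bounded by a function of $\delta$ that tends to zero with $\delta$ and depends only on $n,N,\kappa$. "Near" means within a small distance. These bounds will be enlarged a number of times depending only on $n$.

For a space $T$ mapped to $B$, write $T_S$ for the part over $S\subset B$. A system of groups indexed by sets $S$ is *eventually zero* if enlarging $S$ by a small radius induces the zero map. Eventual isomorphisms and eventual connectivity are defined accordingly. By induction on degree, a geometric complex whose homology is eventually zero through a given degree has a small contraction through that degree.

Both $q$ and $qg$ are $4$-connected with small control. Hence $Y$ and $Z$ are eventually nonempty, connected, and simply connected over small balls of $B$, and also over small balls of $B'$. In particular, the orientation sheaves are trivial on the sets over which we use duality.

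*Step 1: a model for the kernel.* Let $\Gamma_0$ be the 3-skeleton of the nerve of a $\delta$-cover of $H$. Put $\Gamma=\Gamma_0\times[0,\Lambda]$ and map it to $A$, preserving height. Since $\dim\Gamma\le4$, this map has an approximate lift $\varphi:\Gamma\to Y$. Near $A$, both $\Gamma\to B$ and $\varphi$ are $3$-connected with small control.

We shall enlarge $\Gamma$ to a finite complex $P$ by attaching small cells of dimensions between $k+1$ and $p$. At each stage we keep an extension $\varphi:P\to Y$, a retraction $\rho:P\to\Gamma$, and a small homotopy
$$g\varphi\simeq g\varphi\rho\quad\text{rel }\Gamma.$$
The map $\rho$ provides the control on $P$. Let $R$ be its mapping cylinder, reduced along $\Gamma$, and put $W=Y\cup_\varphi R$. The homotopy extends $g$ to a map $W\to Z$. Each $j$-cell of $P-\Gamma$ gives a $(j+1)$-cell of $W-Y$.

Suppose $k+1\le j\le p$, and let $\alpha:S^j\to W$ be a small map near $A$, with a small null-homotopy in $Z$. We claim that a $j$-cell can be added to $P$ so that the new cell of $W$ is attached along $\alpha$ and is mapped to $Z$ by the given null-homotopy.

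The cells of $R-P$ have dimension at least $k+2$. Near $\alpha$, the 3-skeleton of $Y$ compresses into $P$, so after a small enlargement we may regard $Y$ there as obtained from $P$ by attaching cells of dimension at least 4. Homotopy excision shows that $\pi_j(R,P)\to\pi_j(W,Y)$ is eventually onto for $j\le k+4$. Thus, after a small homotopy, $\alpha$ takes the equator into $P$, one hemisphere into $R$, and the other into $Y$. Attach a $j$-cell to $P$ along the equator. The hemispheres extend $\rho$ and $\varphi$, and the null-homotopy extends the homotopy $g\varphi\simeq g\varphi\rho$. This proves the claim.

Let $C$ be a geometric complex for $(Z,W)$. Initially $W=Y$. Then $C$ has a small contraction $h$ in degrees at most $k+1$, by connectivity, and a small contraction $h'$ in degrees at least $p+2$, by duality. It is also eventually acyclic away from $A$, by condition 2 and the hypothesis over $B'$.

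Suppose $h$ has been defined through degree $j<p$. For each basis element $x$ of degree $j+1$, the chain $x-h\partial x$ is a small cycle. If $x$ is far from $A$, this cycle bounds a small chain. Otherwise the eventual Hurewicz theorem represents it by a small disk in $Z$ with boundary in $W$. Use the claim to attach a $j$-cell to $P$. This adds a generator of degree $j+2$ to $C$ and makes the cycle bound. Hence $h$ extends through degree $j+1$.

We arrive at a contraction $h$ through degree $p$. No generator of degree greater than $p+1$ has been added, so $h'$ is still available. On $C_{p+1}$ put
$$e=(1-\partial h')(1-h\partial).$$
This is a small idempotent that kills boundaries. Its image consists of cycles, and $\operatorname{im}e\to C$ is a small chain equivalence. If $x$ is far from $A$, the cycle $ex$ bounds, so $ex=e^2x=0$.

By (D), there is a small isomorphism $\operatorname{im}e\oplus F\cong F'$ with $F,F'$ located near $A$. For each basis element of $F$, wedge a $(p-1)$-sphere onto $\Gamma$ at a nearby point, and let $\varphi$ and $\rho$ be constant on it. This adds $F$ to $C$ in degree $p+1$. The basis of $F'$ now gives small cycles. Attach one $p$-cell to $P$ for each of them. The resulting complex $C$ has a small contraction in all degrees.

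Consequently $H_*(W_S)\to H_*(Z_S)$ is an eventual isomorphism for all open $S\subset B$. Since $g_*$ is onto, the Mayer–Vietoris sequence of $W$ shows that $\varphi_*$ is an eventual isomorphism
$$\ker\bigl(H_*(P_S)\xrightarrow{\rho_*}H_*(\Gamma_S)\bigr)\longrightarrow\ker\bigl(H_*(Y_S)\xrightarrow{g_*}H_*(Z_S)\bigr).\tag{1}$$

*Step 2: embedding the model up to shape.* We may take $P$ to be a polyhedron. Perturb $\varphi$ so that:

- (a) $\varphi(P)$ is a $Z_k$-set;
- (b) no double point of $\varphi$ lies in the $k$-skeleton of any iterated barycentric subdivision of $P$;
- (c) $\varphi$ has no triple points.

Each requirement is a countable intersection of open conditions. For (a) and (b), density follows from (A), since $k+p<n$.

For (c), take disjoint subpolyhedra $P_1,P_2,P_3$. Make $T_1=\varphi(P_1)$ a $Z_k$-set, so that $\dim T_1\le p$. By dimension theory there is a $\sigma$-compact $D_1\subset T_1$ with $\dim D_1\le k$ and $\dim(T_1-D_1)\le p-k-1\le2$. Compact subsets of $D_1$ are $Z_p$-sets by (A), so we can make $\varphi(P_2)$ miss $D_1$. Then $T_1\cap\varphi(P_2)$ is a $Z_2$-set of dimension at most 2, and $\varphi(P_3)$ can be pushed off it.

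Put
$$\Sigma=\{(a,b)\in P\times P:a\ne b,\ \varphi(a)=\varphi(b)\}.$$
By (c), projection to $P$ embeds each compact subset of $\Sigma$. By (b), the image admits arbitrarily small maps to dual skeleta of dimension $p-k-1$. Hence $\dim\Sigma\le2$.

Choose small paths $\omega_{ab}$ in $P$ from $a$ to $b$, continuously in $(a,b)\in\Sigma$, with $\omega_{ba}$ the reverse of $\omega_{ab}$. Near the diagonal use Euclidean segments followed by a neighborhood retraction onto $P$. These paths shrink to points as $d(a,b)\to0$. The remaining extension problem is compact and of dimension at most 3, and it is solved by the $3$-connectivity of $P\to B$ near $A$.

For each unordered pair $\{a,b\}$ attach a half-disk to $P$, with its diameter along $\omega_{ab}$. Topologize these as a family over $\Sigma/\pm$ whose members shrink to points at the diagonal. We obtain a finite-dimensional compactum $T$. Pushing half-disks to their diameters gives a deformation retraction $r:T\to P$.

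Now collapse each free semicircle to a point. By (c) the semicircles are disjoint, so the quotient map $\pi:T\to J$ is cell-like. The space $J$ contains $\varphi(P)$, with $\pi|P=\varphi$, and $J-\varphi(P)$ has dimension at most 4.

The inclusion of $\varphi(P)$ in $Y$ extends over a neighborhood in $J$. The $4$-connectivity of $qg$ extends it over all of $J$, with each half-disk having small image. Since $\varphi(P)$ is a $Z_4$-set and $n>8$, general position and Baire's theorem turn this extension, relative to $\varphi(P)$, into an embedding whose image is a $Z_2$-set. We regard $J$ as a subset of $Y$.

This subset has the following property:

> **(2)** Every neighborhood $O$ of $J$ contains a neighborhood $O'$ with a map $\sigma:O'\to P$ such that $\sigma\varphi$ is homotopic to $1_P$, and $\varphi\sigma$ is homotopic in $O$ to the inclusion. Both homotopies are small, with bounds independent of $O$.

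To see this, embed $T$ in Euclidean space. Extend $\pi:T\to Y$, $r$, and the deformation over a thin neighborhood of $T$. Take $s$ from (E), and set $\sigma=rs$. The homotopy $h_t$ gives $\sigma\varphi\simeq1_P$. The deformation gives $\varphi\sigma\simeq\pi s$ in $O$, and $\pi s$ is as close to the inclusion of $J$ as we wish. Finally extend $\sigma$ and the homotopy over a neighborhood of $J$.

*Step 3: lowering the model.* Put $\gamma=g\varphi|\Gamma$. By (2), on a neighborhood of $J$ there is a small homotopy from $g$ to $\gamma\rho\sigma$. After a small homotopy of $g$ we may assume that
$$g(y)=\gamma(\xi(y),\tau(y))$$
on a neighborhood $O$ of $J$, where $(\xi,\tau)=\rho\sigma$ takes values in $\Gamma_0\times[0,\Lambda]$.

Choose a continuous $w:Y\to[0,\Lambda]$ that vanishes on $J$ and equals $\Lambda$ outside a compact subset of $O$. Write $N(t)=\{w<t\}$. Fix a small $\eta$ exceeding all previous bounds. We construct $w$ by choosing
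$$N(\Lambda),\ N(\Lambda-\eta),\ N(\Lambda-2\eta),\ \dots$$
in this order, each with closure inside its predecessor. Each can be made as thin as we like once its predecessors are fixed. We require consecutive neighborhoods to satisfy (2), and impose one further requirement in Step 5. Thus $\varphi:P\to N(t)$ is an eventual homotopy equivalence over subsets of $B$, provided $t$ is also allowed a small increase and stays below $\Lambda$.

Define $g'=g$ outside $O$, and on $O$ put
$$g'(y)=\gamma\bigl(\xi(y),\min\{\tau(y),w(y)\}\bigr).$$
The evident homotopy from $g$ to $g'$ is small over $B'$ and lowers height, up to a small error. If $qg=(c_1,c_2)$, then $qg'$ is close to
$$\bigl(c_1,\min\{c_2,w\}\bigr).\tag{3}$$
We show that $g'$ is a small equivalence over $B$.

*Step 4: homology.* Let $U$ be a small ball in $B'$ and $t>0$. Put
$$L=B\cap(U\times[0,t)),\qquad M=B\cap(U\times[0,\Lambda]).$$
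All assertions in this paragraph are eventual, with both $U$ and $t$ allowed to increase. By hypothesis, $g$ and $g'$ are homology isomorphisms over $M$. This handles $t$ near $\Lambda$. For other $t$, formula (3) identifies $g'^{-1}(Z_L)$ with $Y_L\cup N(t)_M$, and the two pieces meet in $N(t)_L$. By (2), the Mayer–Vietoris sequence is
$$\cdots\to H_*(P_L)\to H_*(Y_L)\oplus H_*(P_M)\to H_*(g'^{-1}(Z_L))\to\cdots.$$
By (1), $\rho_*$ is an isomorphism over $M$. Moreover $\Gamma_L\to\Gamma_M$ is a homotopy equivalence. Hence $H_*(P_L)\to H_*(P_M)$ is onto, with kernel $\ker\rho_*$. Applying (1) over $L$ gives
$$H_*(g'^{-1}(Z_L))\cong H_*(Y_L)/\ker g_*\cong H_*(Z_L).$$
This isomorphism is induced by $g'$, because $g$ and $g'$ are homotopic on $Y_L$ as maps into $Z_L$.

Induction on degree now gives a contraction of the kernel complex of $g'$ that is small over $B'$ and raises height by at most a small amount. Transposing it and using duality gives another contraction, small over $B'$, that lowers height by at most a small amount.

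Let $z$ be a small cycle at height $t$. These contractions give $z=\partial a=\partial b$, where $a$ lies below $t$ and $b$ lies above $t$, up to small errors. Write $a-b=\partial v$, with $v$ small over $B'$. Split $v=v_-+v_+$ at height $t$. Then
$$a-\partial v_-=b+\partial v_+$$
is a small chain with boundary $z$. Thus the kernel of $g'$ is eventually acyclic over $B$.

*Step 5: fundamental groups.* Let $V=B\cap(U\times(t-\eta,t+\eta))$ be an $\eta$-ball in $B$. Far from $A$ the map has not changed. Otherwise (3) identifies $g'^{-1}(Z_V)$, up to small errors, with $S_V-\{w\le t-\eta\}$, where
$$S_V=Y_V\cup N(t+\eta)_{U\times(t-\eta,\Lambda]}.$$

If $t$ is near $\Lambda$, then $S_V$ is eventually just $Y_V$. For other $t$, the second piece is eventually equivalent to the corresponding part of $P$, and the intersection of the pieces is eventually equivalent to $P_V$. Both pieces and their intersection are eventually nonempty and simply connected, since the cells added to $\Gamma$ have dimension at least 3. By van Kampen's theorem, so is $S_V$.

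Because $J$ is a $Z_2$-set, the same is true of $S_V-J$. If $t$ is near zero, nothing is removed from the enlarged set $S_V$, and we are done. Otherwise the set whose points must be joined and whose loops must be contracted lies in a compact subset of $Y-J$. This compact set is determined by the neighborhoods $N(s)$ with $s\ge t-2\eta$. Its inclusion into a neighborhood factors up to homotopy through a finite complex. Therefore finitely many paths and disks, all missing $J$, suffice.

Let $V$ range over a finite family such that every $\eta/2$-ball lies in a member. When choosing the next neighborhood $N(s)$ in Step 3, require it to miss the finitely many paths and disks selected so far, and one point of each relevant $S_V-J$. These then lie over a small enlargement of $V$ with respect to $qg'$. Hence $Y$, controlled by $qg'$, is eventually nonempty, connected, and simply connected over $B$.

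Step 4 and the controlled Whitehead theorem now show that $g'$ is a small equivalence. ∎

***Improving all coordinates.*** Lemma 1 can be iterated when the control space is made of cubes. A finite simplicial complex with vertices $1,\dots,N$ is homeomorphic, by radial projection, to
$$B=\{x\in[0,1]^N:\operatorname{supp}x\text{ is a simplex},\ \max_i x_i=1\}.\tag{4}$$
This is a union of faces of the cube. A line in a coordinate direction meets it in a whole unit segment, in one endpoint of that segment, or not at all.

Take any coordinate as height, and stretch the coordinates by any factors at least 1. Conditions 1 and 2 then hold with $\kappa(r)=2r$ for $r<1/4$. For the first, small balls meet a union of faces in star-shaped sets. For the second, the lower point has some other coordinate at its maximum. Raising that coordinate of the upper point to its maximum gives a point of $A$.

**Lemma 2.** *Let $X$ be a compact connected ENR, $n\ge11$, and $\varepsilon>0$. There is $\delta>0$ with the following property. Let $Y,Z$ be closed generalized $n$-manifolds with DDP, let $f:Z\to X$ be a $\delta$-equivalence, and let $g:Y\to Z$ be a $\delta$-equivalence over $X$. Then, for every $\mu>0$, $g$ is $\varepsilon$-homotopic over $X$ to a $\mu$-equivalence.*

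*Proof.* By (F), fix an identification
$$E=X\times Q=B\times Q.$$
Absorb finitely many factors of $Q$ into $B$, subdivide, and give $B$ the form (4). We can thus arrange that each simplex of the triangulation has a neighborhood whose product with $Q$ projects to a set of diameter less than $\varepsilon/4$ in $X$.

If $\delta$ is small, (F) gives a homeomorphism $Z\times Q\to E$ close to $f\times1$. Let $\theta:E\to Z$ be the resulting projection. Then $f\theta$ is close to the projection $E\to X$.

For large $l$, the composite $Z\times\{0\}\to E\to B\times I^l$ is an arbitrarily fine equivalence over $Z$, measured by $\theta$. By (B), it can be replaced by a $UV^3$ map
$$q:Z\to B\times I^l\subset E$$
with $\theta q$ as close to the identity as we wish. In particular, the $X$-coordinate of $q$ is close to $f$.

The projections of $q$ to $B\times I^j$, $j\le l$, are $UV^3$. Its projections to any prescribed finite list of spaces $X\times I^j$ are $4$-connected with arbitrarily fine control when $l$ is large. We choose $l$ and $q$ after $\mu$, so that they meet the finitely many requirements below.

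We improve $g$ in three stages. Before each use of Lemma 1, we apply (B), with the control already achieved, to make $g$ a $UV^k$ map.

*First stage.* Fix a small number $b>0$, depending only on $n$, $B$, and $\varepsilon$, as required in the second stage. By uniform continuity there is $m$ such that sufficiently fine control over $X\times I^m$ implies control $b$ over $B$.

Apply Lemma 1 successively to
$$X\times I,\quad X\times I^2,\quad\dots,\quad X\times I^m,$$
each time stretching the last factor and using it as height. Choose the $m$ tolerances in reverse order. If $\delta$ is sufficiently small, we obtain a $b$-equivalence over $B$, by a homotopy of size less than $\varepsilon/4$ in $X$. This choice of $\delta$ does not depend on $\mu$.

*Second stage.* Say that $g$ has *size* $(a_1,\dots,a_N)$ if it is a 1-equivalence over $B$ in the metric $\max_i|x_i-y_i|/a_i$. There are constants $a_0>0$ and $C>1$, depending only on $n$ and $N$, with the following property. If all $a_i\le a_0$, then, for any $j$ and any sufficiently small $a>0$, we can change the size to
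$$(Ca_1,\dots,Ca_{j-1},\,a,\,Ca_{j+1},\dots,Ca_N).$$
Along the homotopy no coordinate rises by more than $C\max_i a_i$.

Indeed, stretch the $i$th coordinate by $a_0/a_i$ and apply (B). Then stretch the $j$th coordinate as much as necessary and apply Lemma 1 with $\varepsilon=1$. The function $\kappa$ is the same for all these metrics, and the tolerance in Lemma 1 is independent of $\Lambda$. Thus one choice of $a_0$ and $C$ works throughout.

Do this for $j=1,\dots,N$. It is possible if $C^Nb\le a_0$, and it gives control $C^Na$ over $B$, with $a$ arbitrarily small. During these homotopies no coordinate rises by more than $NC^{N+1}b$. By (4), a track starting in a simplex therefore stays in the chosen neighborhood of that simplex, provided $b$ was sufficiently small. Its diameter in $X$ is less than $\varepsilon/4$.

*Third stage.* Choose $m'$ so large that sufficiently fine control over $B\times I^{m'}$ implies control $\mu/2$ over $Z$, measured by $\theta$. Apply Lemma 1 successively to $B\times I,\dots,B\times I^{m'}$. The second stage supplies initial control as fine as these applications require. The tracks are arbitrarily small in $B$, so they have diameter less than $\varepsilon/4$ in $X$.

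Since $\theta q$ is close to the identity, the resulting map is a $\mu$-equivalence. Since the $X$-coordinate of $q$ is close to $f$, the total homotopy has size less than $\varepsilon$ over $X$. ∎

***Proof of Theorem 1.*** Apply Lemma 2 to a controlled homotopy inverse. We obtain the following statement for closed generalized $n$-manifolds $X,Y$ with DDP.

> For each $\varepsilon>0$ there is $\delta_X(\varepsilon)>0$, independent of $Y$, such that if $f:Y\to X$ is a $\delta_X(\varepsilon)$-equivalence, then there are arbitrarily fine equivalences $g:X\to Y$ with $d(fg,1_X)<\varepsilon$.

The corresponding statement holds with $X$ and $Y$ interchanged.

Put $\varepsilon_1=\varepsilon/8$, and let $f_1:Y\to X$ be a $\delta_X(\varepsilon_1)$-equivalence. We construct maps $g_i:X\to Y$ and $f_i:Y\to X$ alternately. Suppose $f_i$ is a $\delta_X(\varepsilon_i)$-equivalence.

Choose $\eta_i\le2^{-i}$ so that $f_i$ takes $\eta_i$-close points to $\varepsilon_i$-close points. Then choose a $\delta_Y(\eta_i)$-equivalence $g_i$ with
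$$d(f_ig_i,1_X)<\varepsilon_i.$$
Next choose $\varepsilon_{i+1}\le\varepsilon_i/2$ so that $g_i$ takes $\varepsilon_{i+1}$-close points to $\eta_i$-close points. Then choose a $\delta_X(\varepsilon_{i+1})$-equivalence $f_{i+1}$ with
$$d(g_if_{i+1},1_Y)<\eta_i.$$

Comparing $f_i$ and $f_{i+1}$ with $f_ig_if_{i+1}$, and $g_i$ and $g_{i+1}$ with $g_if_{i+1}g_{i+1}$, gives
$$d(f_i,f_{i+1})<2\varepsilon_i,\qquad d(g_i,g_{i+1})<2\eta_i.$$
Both sequences converge uniformly, and their limits are inverse to each other. The limit of the $f_i$ is a homeomorphism within $\varepsilon$ of $f_1$. ∎

***Proof of Theorem 2.*** Compose $f'$ with a controlled homotopy inverse of $f$. If $\delta$ is small, the resulting map $g:Y\to Z$ is a small equivalence over $X$, and $fg$ is close to $f'$. By Lemma 2, a homotopy of size less than $\varepsilon/3$ over $X$ makes $g$ an arbitrarily fine equivalence. Theorem 1, applied to $Z$, then approximates it by a homeomorphism as closely as we wish. ∎
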